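# Global stability of a uniform magnetic field for 3D compressible MHD without resistivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the viscous, non-resistive compressible MHD equations on $\mathbb R^3$, barotropic or heat-conducting, have global classical solutions for all small perturbations of a uniformly magnetized state that are integrable in the direction of the field. No symmetry or cancellation condition is imposed. The top Sobolev norm stays small, and the solution decays at optimal rates. The integrability exponent is sharp: for every larger exponent, and in particular in $H^s(\mathbb R^3)$, the uniform state is nonlinearly unstable.

## 1. Introduction

With $D_t=\partial_t+u\cdot\nabla$, consider on $\mathbb R^3$
$$
\begin{aligned}
&D_t\rho+\rho\operatorname{div}u=0,\\
&\rho D_tu+\nabla p=\operatorname{div}\mathbb S+\operatorname{curl}B\times B,\\
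&\rho c_vD_t\theta+\theta p_\theta\operatorname{div}u=\kappa\Delta\theta+\mathbb S:\nabla u,\\
&\partial_tB=\operatorname{curl}(u\times B),\qquad \operatorname{div}B=0 .
\end{aligned}\tag{1.1}
$$
Here $\mathbb S=\mu(\nabla u+\nabla u^T)+\lambda\operatorname{div}u\,I$, and $\mu$, $2\mu+\lambda$, $\kappa$ are positive constants. Put $\tau=1/\rho$. The pressure $p=-\psi_\tau$ and the specific heat $c_v=-\theta\psi_{\theta\theta}$ come from a smooth free energy $\psi(\tau,\theta)$.

A rotation and a change of units reduce any constant state at rest with nonzero field to $(\rho,u,\theta,B)=(1,0,1,e_3)$. We assume only that
$$\alpha:=-p_\tau(1,1)>0,\qquad \bar c:=c_v(1,1)>0,$$
and we set $\beta=p_\theta(1,1)$. This includes ideal polytropic gases. All results also hold for the barotropic system $p=p(\rho)$ with $p'(1)>0$: delete the temperature throughout and put $\beta=0$. Write
$$\mathcal U=(\rho-1,\,u,\,\theta-1,\,B-e_3).$$

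### Previous results

With positive resistivity, global small solutions go back to Kawashima [8]. Liu, Luo and Zhong [12] constructed them in exterior domains with slip and perfectly conducting boundary conditions. That theory relies on magnetic diffusion. Without it, neither $\rho$ nor $B$ is directly dissipated. The best known results near a uniform field are the following.

* **The plane.** Wu and Wu [20] treated the barotropic system for integrable data. Zhu [23] proved stability for data that are merely small in $H^3(\mathbb R^2)$.
* **Three-dimensional slabs.** Tan and Wang [18] and Li [10] treated slabs transversal to the field.
* **The torus $\mathbb T^3$.** Wu and Zhai [21] and Qiao, Sun, Wu and Xu [16] treated Diophantine fields. Li, Li, Wu and Xu [9] treated the field $e_3$ under a reflection symmetry, with a top-order bound that grows in time.
* **Incompressible fluids in the whole space.** See Lin, Xu and Zhang [11], Xu and Zhang [22], Abidi and Zhang [1], Deng and Zhang [5], and Cai, Han and Zhao [3].

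The three-dimensional compressible results above rest on a Poincaré-type inequality along the field, which fails on $\mathbb R^3$. Small-data global existence on $\mathbb R^3$ has remained open, even for barotropic fluids; see the introduction of [17]. We solve this problem.

### Results

Let $\Omega_j=\mathbb R^2\times(j,j+1)$ and
$$\|f\|_{\mathcal H^s_r}=\big\|\big(\|f\|_{H^s(\Omega_j)}\big)_{j}\big\|_{l^r(\mathbb Z)},\qquad 1\le r\le\infty .$$
Thus $\mathcal H^s_2=H^s$. The space $\mathcal H^s_1$ contains every $f$ with $\langle x_3\rangle^{a}f\in H^s$ for some $a>1/2$. Throughout, $s\ge4$ is an integer, $\operatorname{div}B_0=0$, and $\phi_t$ is the flow of $u$.

**Theorem 1 (global stability).** There are $\varepsilon_0,C>0$ such that, if $\varepsilon:=\|\mathcal U_0\|_{\mathcal H^s_1}\le\varepsilon_0$, then (1.1) has a unique global solution $\mathcal U\in C([0,\infty);H^s)$ with $\nabla(u,\theta)\in L^2(0,\infty;H^s)$. It satisfies
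$$\sup_{t\ge0}\|\mathcal U(t)\|_{H^s}+\|\nabla(u,\theta)\|_{L^2(0,\infty;H^s)}\le C\varepsilon,\tag{1.2}$$
$$\|\mathcal U(t)\|_{H^{s-1}}\le C\varepsilon(1+t)^{-1/4},\qquad \|\mathcal U(t)\|_{W^{1,\infty}}\le C\varepsilon(1+t)^{-1/2},\tag{1.3}$$
$$\|\nabla\phi_t-I\|_{L^\infty}\le C\varepsilon,\qquad \int_0^t\|\nabla u\|_{L^\infty}\le C\varepsilon\log(2+t).\tag{1.4}$$

Write $y=(y_h,y_3)$. Let $y_3\mapsto X_0(y)$ be the integral curve of $B_0/\rho_0$ with $X_0(y)-y\to0$ as $y_3\to-\infty$. The net displacement of this field line is
$$\mathcal I(y_h)=\lim_{y_3\to+\infty}\big(X_0(y)-y\big).$$

**Theorem 2 (optimality of the rates).** In Theorem 1, suppose $\mathcal I\not\equiv0$. Then there is $c>0$, depending on the data, such that for large $t$
$$\|\mathcal U(t)\|_{L^2}\ge ct^{-1/4},\qquad \|\mathcal U(t)\|_{L^\infty}\ge ct^{-1/2},\qquad \int_0^t\|\nabla u\|_{L^\infty}\ge c\log t .$$

The hypothesis holds, for example, if $B_0=e_3$ and $\rho_0-1\not\equiv0$ has one sign. So the bound $\nabla u\in L^1(0,\infty;L^\infty)$, the usual route to global existence for such systems, is false here.

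**Theorem 3 (instability).** There is $\varepsilon_*>0$ with the following property. For all $r>1$ and $\delta,R>0$ there is $\mathcal U_0\in C_c^\infty$ with $\|\mathcal U_0\|_{\mathcal H^s_r}\le\delta$ whose solution satisfies, at some time in its interval of existence,
$$\|\mathcal U(t)\|_{L^\infty}\ge\varepsilon_*\quad\text{or}\quad\|\mathcal U(t)\|_{H^s}\ge R.$$

Thus (1.2) holds for data small in $\mathcal H^s_r$ if and only if $r=1$. The case $r=2$ shows that $H^s$ stability, true with resistivity and true without it in the plane [23], fails on $\mathbb R^3$. Theorem 3 does not assert blow-up.

By uniqueness, data symmetric under reflection in $x_1=0$ give global solutions in a half-space with the boundary conditions of [12]. We do not treat curved boundaries.

### Method

We use Lagrangian coordinates in which field lines are straight, as in [11, 22]. The total pressure is an unknown, as in [9, 23].

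The main point is the control of the deformation gradient $F$. The norm $\|\nabla u\|_{H^{s-1}}$ decays on average like $t^{-3/4}$, so $F(t)-F(0)$ may grow like $t^{1/4}$ in $H^{s-1}$. But the frozen-in law makes $\partial_3F$ decay like $t^{-1/4}$ in $H^{s-2}$. On slabs of thickness $\sqrt t$ these two rates balance exactly, and $F-I$ remains a small multiplier. A div–curl estimate handles low frequencies. At top order, a tensorial pull-back removes the non-integrable stretching terms.

## 2. Field-line coordinates

We use the classical local theory of symmetric hyperbolic–parabolic systems [8, 19]. If $\mathcal U_0\in H^s$ and $\|\mathcal U_0\|_{L^\infty}$ is below a fixed constant, there is a unique solution with $\mathcal U\in C([0,T];H^s)$ and $\nabla(u,\theta)\in L^2(0,T;H^s)$. The time $T$ and these norms are controlled by $\|\mathcal U_0\|_{H^s}$. On bounded sets of $H^s$, solutions depend continuously on the data in $L^2$.

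Write $m=s-1\ge3$, $\|\cdot\|=\|\cdot\|_{L^2}$, and $Z=B/\rho$. Then
$$D_tZ=Z\cdot\nabla u,\qquad D_t\tau=\tau\operatorname{div}u.\tag{2.1}$$

**Lemma 2.1.** For small $\varepsilon$ there is a diffeomorphism $X_0=\mathrm{id}+Y$, with $Y\to0$ as $y_3\to-\infty$, such that
$$\partial_3X_0=Z_0\circ X_0,\qquad \det\nabla X_0=\tau_0\circ X_0,\qquad \|Y\|_{\mathcal H^s_\infty}+\|\mathcal U_0\circ X_0\|_{\mathcal H^s_1}\lesssim\varepsilon .$$

*Proof.* For $Y$ in a small closed ball of $\mathcal H^s_\infty$, the map $\mathrm{id}+Y$ is a diffeomorphism. Since $H^{s-1}(\Omega_j)$ multiplies $H^k(\Omega_j)$ for $0\le k\le s-1$, the chain rule gives
$$\|f\circ(\mathrm{id}+Y)\|_{H^s(\Omega_j)}\lesssim\sum_{|i-j|\le1}\|f\|_{H^s(\Omega_i)}.$$
Define
$$\mathcal TY(y)=\int_{-\infty}^{y_3}(Z_0-e_3)\circ(\mathrm{id}+Y)(y_h,y_3')\,dy_3'.$$
Then
$$\|\mathcal TY\|_{H^s(\Omega_j)}\lesssim\sum_{i\le j+1}\|Z_0-e_3\|_{H^s(\Omega_i)}\lesssim\varepsilon,\qquad \|\mathcal TY-\mathcal TY'\|_{L^\infty}\lesssim\varepsilon\|Y-Y'\|_{L^\infty}.$$
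The ball is complete in the $L^\infty$ metric, so $\mathcal T$ has a fixed point. The first bound also shows that $Y,\nabla Y\to0$ as $y_3\to-\infty$.

Since $\operatorname{div}(\rho_0Z_0)=0$, Liouville's formula shows that $(\rho_0\circ X_0)\det\nabla X_0$ is independent of $y_3$. Its limit at $-\infty$ is $1$. ∎

Set $X(t)=\phi_t\circ X_0$. In Sections 2–7 all unknowns are functions of $(t,y)$ through $x=X(t,y)$. Thus $\partial_t$ is the material derivative and $\nabla=\nabla_y$. Define
$$F=(\partial_jX_i),\qquad \Phi=F-I,\qquad A=\operatorname{cof}F,\qquad \mathcal C=A-I .$$
The Eulerian gradient is $\bar\nabla=F^{-T}\nabla$. By (2.1), the identities $\partial_3X=Z$ and $\det F=\tau$ persist in time. Together with Piola's identity, they give
$$\tau\bar\partial_i=A_{ij}\partial_j,\qquad \partial_j\mathcal C_{ij}=0,\qquad Z\cdot\bar\nabla=\partial_3,\qquad \partial_t\Phi=\nabla u,\qquad \partial_3\Phi=\nabla Z.\tag{2.2}$$
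With $\Pi=p+\frac12|B|^2$, system (1.1) becomes
$$
\begin{aligned}
&\partial_t\tau=A_{ij}\partial_ju_i,\qquad \partial_tZ=\partial_3u,\\
&\partial_tu_i=-A_{ij}\partial_j\Pi+\partial_3B_i+\partial_j(A_{kj}\mathbb S_{ik}),\\
&c_v\partial_t\theta+\theta p_\theta A_{ij}\partial_ju_i=\kappa\,\partial_j(A_{ij}\bar\partial_i\theta)+\tau\,\mathbb S:\bar\nabla u .
\end{aligned}\tag{2.3}
$$

Our unknowns are $U=(q,z,u,\vartheta)$, where
$$q=p(\tau,1)-p(1,1)+\tfrac12(|B|^2-1),\qquad z=Z-e_3,\qquad \vartheta=\theta-1 .$$
We write $v=(u,\vartheta)$. To first order $q=z_3-(1+\alpha)(\tau-1)$, so $\mathcal U\mapsto U$ is a diffeomorphism near $0$. Put
$$\chi=(1+\alpha)^{-1}\in(0,1),\qquad M=\operatorname{diag}(1,1,1-\chi),\qquad b=Mz+\chi qe_3 .$$
Then $B=e_3+b+O(|U|^2)$ and $\Pi=\mathrm{const}+q+\beta\vartheta+O(|U||\vartheta|)$.

Let $\mathsf h$ denote any smooth tensor-valued function of $(\Phi,U)$ near $0$, and $\mathsf h_0$ any such function vanishing at $0$. Juxtaposition denotes contraction. By (2.2),
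$$\partial_3\mathsf h=\mathsf h\nabla U.\tag{2.4}$$
Let $\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$. We multiply the last equation of (2.3) by $\bar c/c_v$, expand, and use Piola's identity. This gives
$$
\begin{aligned}
\chi\partial_tq+\operatorname{div}(Mu)&=f_q,\\
\partial_tz-\partial_3u&=0,\\
\partial_tu-\mathcal Lu+\nabla(q+\beta\vartheta)-\partial_3b&=f_u,\\
\bar c\,\partial_t\vartheta-\kappa\Delta\vartheta+\beta\operatorname{div}u&=f_\vartheta,
\end{aligned}\tag{2.5}
$$
where
$$
\begin{aligned}
f_q&=-\mathcal C_{ij}\partial_ju_i+\mathsf hU\nabla u,\\
f_u&=-\mathcal C\nabla(q+\beta\vartheta)+\operatorname{div}(\mathsf h_0\nabla u+\mathsf hUU),\\
f_\vartheta&=-\beta\,\mathcal C_{ij}\partial_ju_i+\operatorname{div}(\mathsf h_0\nabla\vartheta)+\mathsf hU\nabla u+\mathsf h\nabla U\nabla v .
\end{aligned}\tag{2.6}
$$
The magnetic constraint reads $\operatorname{div}(A^T(B-e_3))=0$, that is,
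$$\operatorname{div}b=\operatorname{div}H,\qquad H=-\mathcal C^Tb+\mathsf hUU.\tag{2.7}$$

## 3. Product estimates

Let $\ell=(1+t)^{1/2}$. For $j\ge1$ define the time-dependent norm
$$\|f\|_j^2=\|f\|_{H^j}^2+\ell^2\|\partial_3f\|_{H^{j-1}}^2 .$$
Let $\Sigma$ range over slabs made of $\lceil\ell\rceil$ consecutive $\Omega_i$, and let $\|f\|_{j,\Sigma}$ be the same norm on $\Sigma$. Set
$$[f]=\ell^{-1/2}\sup_\Sigma\|f\|_{m,\Sigma}.$$
All constants below are independent of $t$.

**Lemma 3.1.**

(a) $\|f\|_{\mathcal H^{m-1}_\infty}+\|f\|_{W^{1,\infty}}\lesssim[f]\lesssim\ell^{-1/2}\|f\|_m$.

(b) $\|fg\|_j\lesssim[f]\,\|g\|_j$ for $1\le j\le m$.

(c) If $h$ is smooth, $h(0)=0$ and $[f]$ is small, then $[h(f)]\lesssim[f]$.

*Proof.* The one-dimensional Sobolev inequality on an interval of length comparable to $\ell$ gives
$$\max_{\Omega_i\subset\Sigma}\|g\|_{H^{j-1}(\Omega_i)}\lesssim\ell^{-1/2}\|g\|_{j,\Sigma}.\tag{3.1}$$
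Next,
$$\int\frac{d\xi}{\langle\xi\rangle^2(\langle\xi\rangle^2+\ell^2\xi_3^2)}\le\frac\pi\ell\int\frac{d\xi_h}{\langle\xi_h\rangle^3}\lesssim\ell^{-1}.$$
By Cauchy–Schwarz, $\|g\|_{W^{1,\infty}}\lesssim\ell^{-1/2}\|g\|_3$. Apply this to $f$ times a cutoff in $y_3$ at scale $\ell$. With (3.1), this proves (a).

Let $\nabla_\ell=(\partial_1,\partial_2,\ell\partial_3)$, so that $\|g\|_{j,\Sigma}\simeq\|g\|_{L^2(\Sigma)}+\|\nabla_\ell g\|_{H^{j-1}(\Sigma)}$. Since $m-1\ge2$, the space $H^{m-1}(\Omega_i)$ multiplies $H^{j-1}(\Omega_i)$. Applying (3.1) to the undifferentiated factor gives
$$\|f\nabla_\ell g\|_{H^{j-1}(\Sigma)}+\|g\nabla_\ell f\|_{H^{j-1}(\Sigma)}\lesssim\ell^{-1/2}\|f\|_{m,\Sigma}\|g\|_{j,\Sigma}.$$
Summing the squares over a partition into slabs $\Sigma$ proves (b).

For (c), write $\nabla_\ell h(f)=h'(f)\nabla_\ell f$. By (a) and the composition estimate on each $\Omega_i$, the function $h'(f)-h'(0)$ is bounded in $\mathcal H^{m-1}_\infty$. It therefore multiplies $H^{m-1}(\Sigma)$. ∎

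The next lemma is a div–curl estimate in the spirit of [4, 13]. Write $L^a_3L^{a'}_h=L^a(\mathbb R_{y_3};L^{a'}(\mathbb R^2_{y_h}))$.

**Lemma 3.2.** If $\operatorname{div}V=0$, then
$$\|V\cdot\nabla w\|_{\dot H^{-1}}\lesssim\|V\|_{L^\infty_3L^2_h}\|\nabla w\|,\qquad 
\|V\cdot\nabla w\|_{\dot H^{-1}}\lesssim\|V\|\,\|\nabla w\|^{1/2}\|\partial_3\nabla w\|^{1/2}.$$

*Proof.* Let $w_i$ and $\varphi_j$ be the homogeneous Littlewood–Paley pieces of $w$ and of a test function $\varphi$. We have
$$T_{ij}:=\int\varphi_jV\cdot\nabla w_i=-\int w_iV\cdot\nabla\varphi_j .$$
Put the derivative on the factor of lower frequency, and estimate that factor in $L^\infty_h$ by Bernstein's inequality in $\mathbb R^2$. For $(a,a')=(\infty,2)$ or $(2,\infty)$, this gives
$$|T_{ij}|\lesssim2^{-|i-j|}\,\|V\|_{L^a_3L^2_h}\;2^i\|w_i\|_{L^{a'}_3L^2_h}\;2^j\|\varphi_j\|.$$
Sum by Young's inequality. In the second case use $\|w_i\|_{L^\infty_3L^2_h}^2\le2\|w_i\|\|\partial_3w_i\|$. ∎

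## 4. The linear system

In Fourier variables, the homogeneous system (2.5) is $\dot W=\mathbb L(\xi)W$ for $W=(q,z,u,\vartheta)\in\mathbb C^8$. We may assume $\xi_3\neq0$. Use the Hermitian norm
$$|W|^2=\chi|q|^2+Mz\cdot\bar z+|u|^2+\bar c|\vartheta|^2 .$$
Since $\nabla q-\partial_3b=M(\nabla q-\partial_3z)$, the first-order part of $\mathbb L$ is skew-adjoint. Hence
$$\mathbb L(\xi)^*=\mathbb L(-\xi),\qquad \tfrac d{dt}|W|^2\le-c|\xi|^2|v|^2 .$$
The vector $n=(\xi_3,\xi,0,0)$ is annihilated by both $\mathbb L$ and $\mathbb L^*$. Also $|n|=|\xi|$ and $\langle W,n\rangle=\xi\cdot b$. So the orthogonal projection $P$ onto $n^\perp$ commutes with $\mathbb L$, and
$$(I-P)W=\frac{\xi\cdot b}{|\xi|^2}\,(\xi_3,\xi,0,0).\tag{4.1}$$
Set $S(t)=e^{t\mathbb L}P$ and
$$k=\min(|\xi|^2,1),\qquad d=\min\Big(|\xi|^2,\frac{\xi_3^2}{|\xi|^2}\Big),\qquad \Lambda W=\big(\sqrt k\,q,\ \sqrt d\,z,\ |\xi|u,\ |\xi|\vartheta\big).$$
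Note that $\xi_3^2/\langle\xi\rangle^2\le d\le k\le|\xi|^2$ and $d\le|\xi_3|$.

**Lemma 4.1.** For some $c>0$, with $K(t)=de^{-cdt}+ke^{-ckt}+|\xi|^2e^{-c|\xi|^2t}$,
$$|S(t)|\lesssim e^{-cdt},\qquad |\Lambda S(t)|^2+|S(t)\Lambda|^2+|\Lambda S(t)\Lambda|\lesssim K(t).$$
The same bounds hold with $S(t)$ replaced by $(1+td)^{1/2}S(t)$.

*Proof.* We use compensating functionals, as in [8]. The constant $c$ may decrease from line to line. Let $W$ be a solution with $\xi\cdot b=0$ and $|W(0)|=1$. Put
$$I_1=\frac k{|\xi|^2}\operatorname{Re}(\bar u\cdot i\xi q),\qquad I_2=-\frac d{\xi_3^2}\operatorname{Re}(\bar u\cdot i\xi_3z).$$
Then $|I_1|\le|u||q|$ and $|I_2|\le|u||z|$. Since $\xi\cdot b=0$, the term $\partial_3b$ does not contribute to $\dot I_1$, and
$$\dot I_1\le-k|q|^2+Ck\big(|\xi||u||q|+|\vartheta||q|+|u|^2\big)\le-\tfrac12k|q|^2+C|\xi|^2|v|^2 .$$
The constraint also gives $M\xi\cdot z=-\chi\xi_3q$ and $\xi\cdot z=\chi\xi_3(z_3-q)$. Using these in the pressure terms,
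$$
\begin{aligned}
\dot I_2&\le-(1-\chi)d|z|^2+Cd\big(|q|^2+|v|^2+|\vartheta||z|\big)+C\frac{d|\xi|^2}{|\xi_3|}|u||z|\\
&\le-cd|z|^2+Ck|q|^2+C|\xi|^2|v|^2,
\end{aligned}
$$
because $d|\xi|^2/|\xi_3|\le\sqrt d\,|\xi|$. For small $\delta>0$, the functional $|W|^2+\delta I_1+\delta^2I_2$ is equivalent to $|W|^2$, and its derivative is at most $-cd|W|^2$. This proves the first bound.

Next we show $|\Lambda W|^2\lesssim K$. This is already known for the $z$ component, and for all components if $d=|\xi|^2$. So assume $d=\xi_3^2/|\xi|^2$. We use
$$\int_0^t\nu e^{-c\nu(t-t')}\,\nu'e^{-c\nu't'}\,dt'\lesssim\nu'e^{-c\nu't/2}\qquad(\nu\ge\nu'>0).\tag{4.2}$$
Let $E=\chi|q|^2+|u|^2+\bar c|\vartheta|^2+\delta I_1$. The only new term in its derivative is $O(|\xi_3||z||u|)=O(\sqrt d|z|\,|\xi||u|)$. Hence
$$\dot E+ckE\le Cd|z|^2,$$
and (4.2) gives $kE\lesssim ke^{-ckt}+de^{-cdt}$. This suffices for $|\xi|\le1$. For $|\xi|\ge1$ we have $k=1$ and
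$$\tfrac d{dt}\big(|u|^2+\bar c|\vartheta|^2\big)+c|\xi|^2|v|^2\le C\big(|q|^2+d|z|^2\big).$$
A second use of (4.2) gives $|\xi|^2|v|^2\lesssim K$.

The bound on $S\Lambda$ follows by taking adjoints. The bound on $\Lambda S\Lambda$ follows from $S(t)=S(t/2)^2$. Finally, the exponentials absorb powers of $1+td$. ∎

Uniformly in $\xi$, we have $\int_0^\infty K\lesssim1$ and $K(t)\lesssim1/t$. Hence, if $\partial_t\hat W=\mathbb L\hat W+\Lambda\hat g+\hat h$ on $[0,T]$, Duhamel's formula and Young's inequality give, for each $\xi$,
$$\|P\hat W\|_{L^\infty_t}+\|\Lambda P\hat W\|_{L^2_t}\lesssim|\hat W(0)|+\|\hat g\|_{L^2_t}+\|\hat h\|_{L^1_t}.\tag{4.3}$$

We also need a version with decay. For $a(t)\ge0$ put
$$\{a\}_T=\sup_{0\le t\le T}(1+t)^{1/4}\|a\|_{L^2(t,T)} .$$
Then $\{\ell^{-3/2}\}_T\lesssim1$. Summing over dyadic time intervals gives, for $t\le T$,
$$\int_0^ta\lesssim\ell(t)^{1/2}\{a\}_T,\qquad \int_0^t\ell^{-1/2}a\lesssim\log(2+t)\,\{a\}_T,\qquad \int_0^t\ell^{-1}a\lesssim\{a\}_T.\tag{4.4}$$

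**Lemma 4.2.** If $\partial_t\hat W=\mathbb L\hat W+\Lambda\hat g$ on $[0,T]$, then
$$\sup_{t\le T}\ell^{1/2}\|PW\|_m+\{\|\Lambda PW\|_m\}_T\lesssim\|W(0)\|_{\mathcal H^s_1}+\{\|g\|_m\}_T .$$

*Proof.* The norm $\|\cdot\|_m$ has Fourier weight
$$\varpi_t=\langle\xi\rangle^m\big(1+(1+t)\xi_3^2/\langle\xi\rangle^2\big)^{1/2},$$
and $\varpi_t\le(1+(t-t')d)^{1/2}\varpi_{t'}$ for $t'\le t$. By Lemma 4.1,
$$\varpi_t|P\hat W(t)|\lesssim e^{-cdt}\langle\xi\rangle^m|\hat W(0)|+\int_0^tK(t-t')^{1/2}\varpi_{t'}|\hat g(t')|\,dt'.$$
For $t\le1$, Cauchy–Schwarz gives the required bound. Let $t\ge1$.

On $|\xi_3|\ge\langle\xi_h\rangle$ the first term decays exponentially. On the complement, its squared $L^2$ norm is at most
$$C\int\langle\xi_h\rangle^{2m}e^{-ct\xi_3^2/\langle\xi_h\rangle^2}|\hat W(0)|^2d\xi\lesssim t^{-1/2}\int\langle\xi_h\rangle^{2m+1}\sup_{\xi_3}|\hat W(0)|^2d\xi_h\lesssim t^{-1/2}\|W(0)\|_{\mathcal H^s_1}^2,$$
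where the last step is Minkowski's inequality.

Split the Duhamel integral at $t/2$. By (4.4), its $L^2_\xi$ norm is at most
$$Ct^{-1/2}\int_0^{t/2}\|g\|_m+C\Big(\int_{t/2}^t\|g\|_m^2\Big)^{1/2}\lesssim t^{-1/4}\{\|g\|_m\}_T .$$
This proves the bound on $PW$. Now restart Duhamel's formula at time $t$. Lemma 4.1 and Young's inequality give
$$\int_t^T\|\Lambda PW\|_m^2\lesssim\|PW(t)\|_m^2+\int_t^T\|g\|_m^2,$$
which proves the remaining bound. ∎

## 5. The nonlinear decay estimate

Define
$$\mathsf E=\|U\|_m,\qquad \mathsf D=\|\nabla v\|_m+\|(\nabla q,\partial_3z)\|_{m-1},\qquad \Theta(T)=\sup_{t\le T}\ell^{1/2}\mathsf E+\{\mathsf D\}_T .$$

**Proposition 5.1.** If $\varepsilon$ is small, then $\Theta\lesssim\varepsilon$ and $[\Phi]\lesssim\varepsilon$ throughout the interval of existence.

*Proof.* The function $\Theta$ is continuous, and $\Theta(0)\lesssim\varepsilon$. So it suffices to prove
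$$\Theta\lesssim\varepsilon+\delta\Theta\qquad\text{whenever }\delta:=\varepsilon+\Theta(T)\text{ is small}.\tag{5.1}$$

*Step 1: the deformation.* By (2.2), Lemma 2.1 and (4.4), on every slab $\Sigma$,
$$\|\Phi(t)\|_{m,\Sigma}\lesssim\|\Phi(0)\|_{H^m(\Sigma)}+\int_0^t\|\nabla u\|_{H^m}+\ell\|\nabla z\|_{H^{m-1}}\lesssim\ell^{1/2}(\varepsilon+\Theta).$$
Hence $[\Phi]\lesssim\delta$. Also $[U]\lesssim\Theta\ell^{-1}$. By Lemma 3.1, for $1\le j\le m$,
$$\|\mathsf h_0f\|_j\lesssim\delta\|f\|_j,\qquad \|\mathsf hf\|_j\lesssim\|f\|_j.\tag{5.2}$$

*Step 2: the forcing.* Write the forcing in (2.5) as $\Lambda g$, and put
$$\|f\|_*=\|f\|_{\dot H^{-1}}+\ell\|\partial_3f\|_{\dot H^{-1}}.$$
A term $f$ of $f_q$ contributes at most $C(\|f\|_*+\|f\|_m)$ to $\|g\|_m$. A term $f$ of $f_u$ or $f_\vartheta$ contributes at most $C(\|f\|_*+\|f\|_{m-1})$, and at most $C\|N\|_m$ if $f=\operatorname{div}N$. There are three kinds of terms in (2.6).

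(i) *Terms $V\cdot\nabla w$, where $V$ is a row of $\mathcal C$ and $w$ is a component of $(q,v)$.* By (5.2), $\|V\cdot\nabla w\|_{m-1}\lesssim\delta\mathsf D$. In $f_q$ only components of $u$ occur, and there $\|V\cdot\nabla w\|_m\lesssim\delta\mathsf D$.

Both $V$ and $\partial_3V$ are divergence-free. Moreover $\|V\|_{L^\infty_3L^2_h}\lesssim[V]\lesssim\delta$ and $\|\partial_3V\|\lesssim\|\nabla z\|\lesssim\Theta\ell^{-1/2}$. Lemma 3.2 gives
$$\|V\cdot\nabla w\|_*\lesssim\delta\big(\|\nabla w\|+\ell\|\partial_3\nabla w\|\big)+\ell\,\|\partial_3V\|\,\|\nabla w\|^{1/2}\|\partial_3\nabla w\|^{1/2}\lesssim\delta\mathsf D .$$

(ii) *Terms $\operatorname{div}N$ with $N=\mathsf h_0\nabla v+\mathsf hUU$.* Here
$$\|N\|_m\lesssim\delta\mathsf D+[U]\mathsf E\lesssim\delta\mathsf D+\Theta^2\ell^{-3/2}.$$

(iii) *Terms $f=\mathsf hf_1\nabla v$.* Take $j=m$ if $f_1=U$, and $j=m-1$ if $f_1=\nabla U$. The latter case does not occur in $f_q$. Then
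$$\|f\|_j\lesssim[\nabla v]\,\|\mathsf hf_1\|_j\lesssim\mathsf E\mathsf D,\qquad \|f\|_{L^1}+\ell\|\partial_3f\|_{L^1}\lesssim\|\mathsf hf_1\|_1\|\nabla v\|_1\lesssim\mathsf E\mathsf D .$$
Since $L^1\cap L^2\subset\dot H^{-1}(\mathbb R^3)$, also $\|f\|_*\lesssim\mathsf E\mathsf D$.

Altogether, $\{\|g\|_m\}_T\lesssim\delta\Theta$. Since $\sqrt k\ge|\xi|/\langle\xi\rangle$ and $\sqrt d\ge|\xi_3|/\langle\xi\rangle$, Lemma 4.2 shows that $PU$ contributes at most $C(\varepsilon+\delta\Theta)$ to $\Theta$.

*Step 3: the constraint.* By (4.1) and (2.7), $(I-P)U$ contributes at most $C\|H\|_m\lesssim\delta\mathsf E$ to $\mathsf E$, and at most $C\|\partial_3H\|_{m-1}$ to $\mathsf D$. By (2.4), $\partial_3H=-\mathcal C^T\partial_3b+\mathsf hU\nabla U$. Therefore
$$\|\partial_3H\|_{m-1}\lesssim\delta\mathsf D+[U]\mathsf E\lesssim\delta\mathsf D+\Theta^2\ell^{-3/2}.$$
This proves (5.1). ∎

## 6. The top derivatives and the proof of Theorem 1

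In view of Theorem 2, the standard Gronwall argument cannot give a uniform $H^s$ bound. We apply (4.3) to suitably modified Eulerian derivatives instead.

### Preliminary bounds

By Proposition 5.1, $F$ and $F^{-1}$ are bounded in $W^{1,\infty}$. So the $L^2$ and $H^{\pm1}$ norms in $x$ and in $y$ are uniformly equivalent, and multiplication by $\mathsf h_0$ has norm $O(\varepsilon)$ on these spaces. From (5.2), Lemma 3.1 and Sobolev's inequality,
$$
\begin{gathered}
\sum_{j\le m}\|\bar\nabla^jU\|+\ell^{1/2}\|(U,\bar\nabla U)\|_{L^\infty}\lesssim\mathsf E\lesssim\varepsilon\ell^{-1/2},\\
\sum_{1\le j\le s}\|\bar\nabla^jv\|+\|\bar\nabla^mq\|+\|\bar\nabla^{m-1}\partial_3z\|+\|\vartheta\|_{L^\infty}+\ell^{1/2}\|(\bar\nabla v,\bar\nabla^2v)\|_{L^\infty}\lesssim\mathsf D .
\end{gathered}\tag{6.1}
$$
Let $\mathbf U=(\mathbf q,\mathbf z,\mathbf u,\boldsymbol\vartheta)=\bar\nabla^sU$ and $\mathbf v=(\mathbf u,\boldsymbol\vartheta)$. On a compact interval of existence $[0,T]$ put
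$$
\begin{gathered}
\mathsf G=\|\mathbf v\|_{H^1}+\|\mathbf q\|+\|\partial_3\mathbf z\|_{H^{-1}},\qquad \mathsf N=\sup_{t\le T}\|\mathbf U\|+\|\mathsf G\|_{L^2(0,T)}<\infty,\\
\mathsf R=\varepsilon\mathsf G+(\varepsilon+\mathsf N)\mathsf D+\varepsilon^2\ell^{-7/6}.
\end{gathered}
$$
Then $\|\mathsf R\|_{L^2(0,T)}\lesssim\varepsilon^2+\varepsilon\mathsf N$.

Multiplication by a function $a$ has norm at most $C(\|a\|_{L^\infty}+\|\nabla a\|_{L^3})$ on $H^{\pm1}$. Rescaling $y_3$ in the embedding $H^1\subset L^3$ gives $\|f\|_{L^3}\lesssim\ell^{-1/6}\|f\|_1$. Consequently
$$\|\mathsf h\,\nabla U\,f\|_{H^{-1}}\lesssim\ell^{-1/6}\mathsf E\,\|f\|_{H^{-1}}.\tag{6.2}$$
Since $\|\mathbf U\|_{H^{-1}}\lesssim\mathsf E$, (2.4) and (6.2) yield
$$\|\partial_3(\mathsf h_0\mathbf U)\|_{H^{-1}}\lesssim\varepsilon\mathsf G+\ell^{-1/6}\mathsf E^2\lesssim\mathsf R.\tag{6.3}$$

In the $x$ variables we use the Moser composition estimate and the Gagliardo–Nirenberg–Moser inequality
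$$\|\bar\nabla^if\,\bar\nabla^jg\|\lesssim\|f\|_{L^\infty}\|\bar\nabla^{i+j}g\|+\|g\|_{L^\infty}\|\bar\nabla^{i+j}f\|.\tag{6.4}$$
If $f,g$ are smooth functions of $U$, then
$$\|[\bar\nabla^m,g]\bar\nabla f\|\lesssim\varepsilon^2\ell^{-3/2},\qquad \|[\bar\nabla^s,g]\bar\nabla f\|_{H^{-1}}\lesssim\varepsilon^2\ell^{-7/6}.\tag{6.5}$$
The first bound follows from (6.1) and (6.4). The second follows from the first, (6.2), and the identity
$$[\bar\nabla^s,g]\bar\nabla f=\bar\nabla\big([\bar\nabla^m,g]\bar\nabla f\big)+\bar\nabla g\,\bar\nabla^sf.$$

### The differentiated equations

We have $\partial_t\mathbf U=\bar\nabla^s\partial_tU-[\bar\nabla^s,u]\cdot\bar\nabla U$.

*The field.* Differentiating $\partial_tz=Z\cdot\bar\nabla u$ gives
$$\partial_t\mathbf z^i_{j_1\dots j_s}=\partial_3\mathbf u^i_{j_1\dots j_s}+\bar\partial_lu_i\,\mathbf z^l_{j_1\dots j_s}-\sum_{a=1}^s\bar\partial_{j_a}u_l\,\mathbf z^i_{j_1\dots l\dots j_s}+\mathbf r^i_{j_1\dots j_s}.$$
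Here $\mathbf r$ is a sum of products $\bar\nabla^jz\,\bar\nabla^{s+1-j}u$ with $1\le j\le m$. Applying (6.4) to $\bar\nabla z$ and $\bar\nabla^2u$ gives $\|\mathbf r\|\lesssim\varepsilon\ell^{-1}\mathsf D$.

Define the pull-back
$$\zeta^i_{j_1\dots j_s}=(F^{-1})_{il}\,\mathbf z^l_{l_1\dots l_s}F_{l_1j_1}\cdots F_{l_sj_s},$$
so that $\zeta=\mathbf z+\mathsf h_0\mathbf z$. Because $\partial_tF=(\bar\nabla u)F$, all the terms $\bar\nabla u\,\mathbf z$ cancel in $\partial_t\zeta$. Using (2.4), we get
$$\partial_t\zeta-\partial_3\mathbf u=\partial_3(\mathsf h_0\mathbf u)+h,\qquad h=\mathsf h\,\mathbf r+\mathsf h\,\nabla U\,\mathbf u .\tag{6.6}$$
Here $\|\mathsf h_0\mathbf u\|_{H^1}\lesssim\mathsf R$ and $\|h\|\lesssim\varepsilon\ell^{-1}\mathsf D$. By (4.4), $\|h\|_{L^1_tL^2}\lesssim\varepsilon^2$.

*The other unknowns.* Let $\sigma$ denote any smooth function of $U$ vanishing at $0$, and let bars denote Eulerian operators. The equations are
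$$
\begin{aligned}
\chi\partial_tq+\bar\nabla\cdot(Mu)&=\sigma\bar\nabla u,\\
\partial_tu-\bar{\mathcal L}u+\tau\bar\nabla\Pi-Z\cdot\bar\nabla B&=\sigma\bar\nabla^2u,\\
\bar c\,\partial_t\vartheta-\kappa\bar\Delta\vartheta+\beta\bar\nabla\cdot u&=\sigma\bar\nabla^2\vartheta+\sigma\bar\nabla u+(1+\sigma)\,\mathbb S:\bar\nabla u .
\end{aligned}
$$
Apply $\bar\nabla^s$. By (6.1) and (6.4), the right side of the first equation and its transport commutator are $O(\mathsf R)$ in $L^2$. The right sides of the other two are $O(\mathsf R)$ in $H^{-1}$. By (6.5), so are their commutators with $u$, $\tau$ and $Z$.

Since $\Pi=\mathrm{const}+q+\beta\vartheta+\sigma\vartheta$, (6.1) and (6.4) give
$$\bar\nabla^s\Pi=\mathbf q+\beta\boldsymbol\vartheta+O_{L^2}(\mathsf R).$$
Write $\bar\nabla^sB=\bar\nabla^m(B'(U)\bar\nabla U)$ and put $\mathbf b=M\zeta+\chi\mathbf qe_3$. Then (6.5) gives
$$\bar\nabla^sB=\mathbf b+\mathsf h_0\mathbf U+O_{L^2}(\varepsilon^2\ell^{-3/2}).\tag{6.7}$$
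By (6.3), $\partial_3\bar\nabla^sB=\partial_3\mathbf b+O_{H^{-1}}(\mathsf R)$. Finally, replacing $\bar\nabla$ by $\nabla$ and $\tau$ by $1$ in the remaining leading terms costs $O(\varepsilon\mathsf G)$ in the respective norms.

Thus, for each choice of derivative indices, $\mathbf W=(\mathbf q,\zeta,\mathbf u,\boldsymbol\vartheta)$ solves (2.5), with the second equation replaced by (6.6) and with
$$\|f_q\|+\|(f_u,f_\vartheta)\|_{H^{-1}}\lesssim\mathsf R .$$

### Closing the estimate

*Frequencies $|\xi|\ge1$.* Here $k=1$ and $\sqrt d=|\xi_3|/|\xi|$. So the forcing has the form $\Lambda g+h$ with $\|g\|\lesssim\mathsf R$, and (4.3) controls $P\mathbf W$.

Since $\bar\nabla\cdot\bar\nabla^sB=0$, (6.7) gives $\operatorname{div}\mathbf b=\operatorname{div}\mathbf H$ with $\mathbf H=\mathsf h_0\mathbf U+O_{L^2}(\varepsilon^2\ell^{-3/2})$. By (4.1),
$$|(I-P)\hat{\mathbf W}|\lesssim|\hat{\mathbf H}|,\qquad |\Lambda(I-P)\hat{\mathbf W}|\lesssim\frac{|\xi_3|}{|\xi|}|\hat{\mathbf H}| .$$
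Moreover $\|\mathbf H\|\lesssim\varepsilon^2+\varepsilon\mathsf N$, and $\|\partial_3\mathbf H\|_{H^{-1}}\lesssim\mathsf R$ by (6.3). On these frequencies, therefore,
$$\|\mathbf W\|_{L^\infty_tL^2}+\|\Lambda\mathbf W\|_{L^2_tL^2}\lesssim\varepsilon+\varepsilon\mathsf N .$$

*Frequencies $|\xi|\le1$.* By (6.1), $\|\mathbf W\|_{H^{-1}}\lesssim\varepsilon$ and $\|(\mathbf q,\mathbf v)\|_{H^{-1}}\lesssim\mathsf D$. Also
$$\zeta=\nabla\bar\nabla^mz+\mathsf h_0\mathbf z,\qquad \partial_3\bar\nabla^mz=\bar\nabla^m\partial_3z-[\bar\nabla^m,Z]\cdot\bar\nabla z .$$
Hence $\|\partial_3\zeta\|_{H^{-2}}\lesssim\mathsf D+\mathsf R$, by (6.1), (6.3) and (6.5).

Combine the two ranges, and return from $\zeta$ to $\mathbf z$ using (6.3). This gives $\mathsf N\lesssim\varepsilon+\varepsilon\mathsf N$. So $\mathsf N\lesssim\varepsilon$, uniformly in $T$.

By the local theory the solution is global, and (1.2) holds. The bounds (1.3) follow from (6.1). The bounds (1.4) follow from $(\nabla\phi_t)\circ X_0=F(t)F(0)^{-1}$, Proposition 5.1, (6.1) and (4.4). This proves Theorem 1. ∎

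## 7. Proof of Theorem 2

By Lemma 2.1, $\mathcal I=\int_{\mathbb R}z(0,\cdot,y_3)\,dy_3$ belongs to $L^2(\mathbb R^2)$. If it is nonzero, it is not constant. So there are $i\in\{1,2\}$ and $\varphi\in C_c^\infty(\mathbb R^2)$ with $|\int\mathcal I\,\partial_i\varphi|=1$. Fix $\omega\in C_c^\infty(\mathbb R)$ with $\omega(0)=1$, and put
$$J_L(t)=\int z(t,y)\,\partial_i\varphi(y_h)\,\omega(y_3/L)\,dy .$$
Then $|J_L(0)|\to1$ as $L\to\infty$. Since $\partial_tz=\partial_3u$, two integrations by parts give
$$\dot J_L=L^{-1}\int\partial_iu\;\varphi\;\omega'(y_3/L)\,dy,\qquad |\dot J_L|\lesssim\min\big(L^{-1/2}\|\nabla u\|,\ \|\nabla u\|_{L^\infty}\big).$$

Let $t\ge1$ and $L=C_1\sqrt t$. By (4.4), $|J_L(t)-J_L(0)|\lesssim C_1^{-1/2}$. Fix $C_1$ so large that $|J_L(t)|\ge\frac12$ for all $t\ge1$. On the other hand,
$$|J_L|\lesssim\min\big(L^{1/2}\|z\|,\ L\|z\|_{L^\infty}\big).$$
This proves the first two lower bounds.

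By (1.3), $|J_L(C_2t)|\le\frac14$ for a large constant $C_2$ independent of $t$. Hence $\int_t^{C_2t}\|\nabla u\|_{L^\infty}\ge c$ for all $t\ge1$. Summing over $t=C_2^j$ proves the third. The Eulerian and Lagrangian norms used here are equivalent. ∎

## 8. Proof of Theorem 3

We return to Eulerian variables. The idea is that a long, weakly braided field can relax only through a large deformation of the fluid, as in the picture of Parker [15] and Moffatt [14]. A large deformation then amplifies a high-frequency perturbation, a device used for the Euler equations by Bourgain and Li [2]; see also [6, 7].

Fix $\varepsilon_*$ small, and suppose the theorem fails for some $r,\delta,R$. Call $\mathcal U_0\in C_c^\infty$ *small* if $\|\mathcal U_0\|_{\mathcal H^s_r}\le\delta$. Every small datum then has a global solution with
$$\|\mathcal U(t)\|_{L^\infty}<\varepsilon_*,\qquad \|\mathcal U(t)\|_{H^s}<R\qquad(t\ge0).\tag{8.1}$$
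In particular $B_3,Z_3\ge\frac12$.

**Step 1: every such solution satisfies $\|\mathcal U(t)\|_{W^{1,\infty}}\to0$.** Let
$$\mathcal G=\psi-(\theta-1)\psi_\theta-\psi(1,1)+p(1,1)(\tau-1).$$
To second order, $\mathcal G=\frac\alpha2(\tau-1)^2+\frac{\bar c}2(\theta-1)^2$, so $\mathcal G\ge0$ under (8.1). The energy and entropy balances give
$$\frac d{dt}\int\Big(\tfrac12\rho|u|^2+\tfrac12|B-e_3|^2+\rho\mathcal G\Big)=-\int\Big(\frac{\mathbb S:\nabla u}\theta+\kappa\frac{|\nabla\theta|^2}{\theta^2}\Big)\le-c\|\nabla(u,\theta)\|^2 .$$
Hence $\nabla(u,\theta)\in L^2((0,\infty)\times\mathbb R^3)$.

Take any $t_n\to\infty$ and $x_n\in\mathbb R^3$. By (8.1) and the equations, a subsequence of $\mathcal U(t_n+\cdot,x_n+\cdot)$ converges in $C([0,1];C^2_{\rm loc})$. The limit lies in $H^s$ at each time and has $\nabla u=0$, $\nabla\theta=0$. So it satisfies $u=0$, $\theta=1$ and
$$\nabla p(\tau,1)=\operatorname{curl}B\times B .$$
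The pressure is constant on field lines, and every field line escapes to infinity because $B_3\ge\frac12$. Thus $\tau\equiv1$.

It follows that $\operatorname{curl}B=aB$ with $a\in C^1$. Taking the divergence gives $B\cdot\nabla a=0$, and $a\to0$ at infinity, so $a=0$. Therefore $B-e_3\in L^2$ is curl-free and divergence-free, and $B=e_3$. All such limits vanish, which proves the claim.

**Step 2: a large deformation.** Let $V\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ be divergence-free and equal to $(x_1,-x_2)$ near $0$. Let $\varphi\in C_c^\infty(0,1)$ have integral $1$. For $N>0$ take
$$\rho_0=\theta_0=1,\qquad u_0=0,\qquad B_0=e_3+\frac NL\,\varphi\Big(\frac{x_3}L\Big)\,(V(x_h),0).$$
For $L\ge1$ this datum has $\mathcal H^s_r$ norm $O(NL^{1/r-1})$. Since $r>1$, we can fix $L$ so that the norm is at most $\delta/2$.

The time-$(L+2)$ flow of $Z_0=B_0$ maps $x_-=(0,0,-1)$ to $x_+=(0,0,L+1)$, with differential $\operatorname{diag}(e^N,e^{-N},1)$. By (2.1), $\phi_t$ conjugates the flow of $Z_0$ to that of $Z(t)$. Put $G_\pm=\nabla\phi_t(x_\pm)$. Since $\|\nabla Z(t)\|_{L^\infty}\to0$ by Step 1,
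$$G_+\operatorname{diag}(e^N,e^{-N},1)=(I+o(1))\,G_-\qquad(t\to\infty).$$
So at some time $t=T$ we have $|G_+^{-T}e_1|\ge\frac12e^N|G_-^{-T}e_1|$. Moreover,
$$G_-^{-T}e_1\times G_-^{-T}e_2=\frac{G_-e_3}{\det G_-}=B(T,\phi_T(x_-)),$$
which has length at least $\frac12$. Hence $|G_+^{-T}e_1|\,|G_-^{-T}e_2|\ge\frac14e^N$.

Thus there are $x_*\in\{x_+,x_-\}$ and $\eta\in\{e_1,e_2\}$ such that $G=\nabla\phi_T(x_*)$ satisfies $|G^{-T}\eta|\ge\frac12e^{N/2}$. The vector $w=G^{-1}G^{-T}\eta/|G^{-T}\eta|^2$ has $w\cdot\eta=1$ and $|Gw|\le2e^{-N/2}$. Choose a ball $O$ about $x_*$, of radius less than $1$, on which
$$|\partial_w\phi_T|\le3e^{-N/2}.\tag{8.2}$$
Note that $\mathcal U_0=0$ on $O$.

**Step 3: amplification.** Take a real $\omega\in C_c^\infty(O)$ with $\|\omega\|=1$. Change only the initial density, setting
$$\tau_0^n=1+c_0\delta\,n^{-s}\,\omega(x)\cos(n\eta\cdot x).$$
For a constant $c_0>0$ depending only on $s$, the new datum is small for all large $n$. Its solution therefore satisfies (8.1).

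By the local theory, $u^n$ is bounded in $L^2(0,T;H^{s+1})$ and converges to $u$ in $C([0,T];L^2)$. Hence the time-$T$ flow maps $\phi^n$ have $\phi^n-\mathrm{id}$ bounded in $H^{s+1}$, and $\phi^n\to\phi_T$ in $C^1$. By (2.1),
$$f_n:=Z_3^n(T)\circ\phi^n=\tau_0^n\,\partial_3\phi^n_3\qquad\text{on }O.$$
We estimate
$$I_n=n^s\int\omega f_n\,e^{-in\eta\cdot x}\,dx$$
in two ways.

First insert the formula for $\tau_0^n$. Since $\eta_3=0$, the constant $1$ contributes
$$-n^s\int\phi_3^n\,\partial_3\omega\;e^{-in\eta\cdot x}\,dx=O(1/n),$$
by the $H^{s+1}$ bound. The oscillating part then gives
$$\lim_{n\to\infty}I_n=\frac{c_0\delta}2\int\omega^2\,Z_3(T)\circ\phi_T\,dx\ge\frac{c_0\delta}4.\tag{8.3}$$

Second, since $w\cdot\eta=1$, we have $|I_n|=|\int\partial_w^s(\omega f_n)e^{-in\eta\cdot x}dx|$. By the chain rule,
$$\partial_w^s(\omega f_n)=\omega\,\big(\nabla^sZ_3^n(T)\circ\phi^n\big)\big[\partial_w\phi^n,\dots,\partial_w\phi^n\big]+r_n .$$
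The remainder $r_n$ is supported in $O$ and contains at most $s-1$ derivatives of $Z^n$ and at most $s$ derivatives of $\phi^n$. By Sobolev multiplication it is bounded in $H^1$, so it contributes $O(1/n)$. The Jacobian of $\phi^n$ is a ratio of densities, hence comparable to $1$. Therefore (8.1) and (8.2) give
$$\limsup_{n\to\infty}|I_n|\le C(s,R)\,e^{-sN/2},$$
with a constant independent of $N$. For large $N$ this contradicts (8.3). ∎
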